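# Solvable groups which are superrigid for integrable measure equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The purpose of this paper is to show that a solvable group of exponential growth can be superrigid for integrable measure equivalence. The examples are affine groups $R\rtimes Q$ over domains $R$ of positive characteristic and dimension at least two.

We prove a *superrigidity theorem*: under a thickness condition on the group of units $Q$, every finitely generated group integrably measure equivalent to $R\rtimes Q$ is virtually isomorphic to it. This applies to the finitely presented group $\mathbb F_2[x^{\pm1},y^{\pm1},(1+x)^{-1},(1+y)^{-1}]\rtimes\mathbb Z^4$, and to the affine group of any such domain after a localization.

We deduce an analogue of *Belinskaya's theorem* for these groups: for free weakly mixing actions, integrable orbit equivalence implies conjugacy. The proofs rest on a *unique continuation theorem* for additive maps whose size is controlled by the valuations at infinity of $R$.

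## 1. Introduction

This paper addresses the following problem: can a solvable group of exponential growth be determined, up to finite groups, by its integrable measure equivalence class? The problem arises from two lines of work.

- Higher rank lattices are rigid under measure equivalence [Fur99], whereas all infinite amenable groups are measure equivalent to each other [OW80]. Integrability conditions [Sha04, BFS13] restore some rigidity for amenable groups, notably for those of polynomial growth [Aus16].
- By Belinskaya's theorem [Bel68], integrably orbit equivalent ergodic actions of $\mathbb Z$ are conjugate up to a flip. This fails for $\mathbb Z^2$ [FF86]. For solvable groups of exponential growth, even finite presentability is not preserved [DKLMT22].

We give a positive answer. The rest of the introduction describes the results and compares them with earlier work.

### 1.1. Couplings

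A *coupling* of finitely generated groups $G$ and $\Gamma$ is a nonzero standard $\sigma$-finite measure space $(\Sigma,m)$ with a left $G$-action and a right $\Gamma$-action. The actions commute, preserve $m$, and admit fundamental domains of finite measure.

Let $X$ be a fundamental domain for $G$. For $x\in X$ and $\gamma\in\Gamma$, write
$$x\gamma=\varphi_x(\gamma)\,(x\cdot\gamma),\qquad \varphi_x(\gamma)\in G,\quad x\cdot\gamma\in X .$$
This defines a measure preserving action of $\Gamma$ on $X$ and a cocycle $\varphi$. Exchanging the groups gives a second cocycle.

The coupling is $L^r$ if the fundamental domains can be chosen so that the word lengths of both cocycles, at each group element, lie in $L^r$. It is *integrable* if it is $L^1$.

We call $G$ *$L^r$-superrigid* if every finitely generated group having an $L^r$ coupling with $G$ is *virtually isomorphic* to $G$. This means that the two groups become isomorphic after passing to finite index subgroups and dividing by finite normal subgroups.

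### 1.2. Affine groups and thickness

Throughout, $R$ is a normal domain of finite type over $\mathbb F_p$, of dimension $d\ge2$, with fraction field $K$. We fix a subgroup $Q\le R^\times$ which spans $R$ additively. The group $R^\times$ is finitely generated, and we write $n$ for the rank of $Q$. Our group is
$$G=R\rtimes Q .$$

We say that $Q$ is *of general type* if each of its subgroups of rank $n-1$ generates a field of transcendence degree $d$. This implies $n>d$.

A linear form $R\to\mathbb F_p$ *sees* a coset of $Q^p$ in $Q$ if it does not vanish identically on it. The *thickness* $\theta$ is the smallest proportion of the $p^n$ cosets seen by a nonzero linear form.

### 1.3. The superrigidity theorem

**Theorem 1.1 (Superrigidity).** *Suppose that $Q$ is of general type, and let $r\ge1$ satisfy $\theta>p^{-r}$. Then $G$ is $L^r$-superrigid.*

The inequality always holds for $r>n$. For $r=1$, it implies general type (Lemma 2.3), and it is satisfied by many groups.

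**Corollary 1.2.** *The following groups are finitely presented, metabelian, of exponential growth, and $L^1$-superrigid.*

1. *The group $\mathbb F_2[x^{\pm1},y^{\pm1},(1+x)^{-1},(1+y)^{-1}]\rtimes\langle x,1+x,y,1+y\rangle$.*
2. *The groups $R\rtimes R^\times$ with $R=R_0[1/g]$. Here $R_0$ is any domain of finite type over $\mathbb F_p$ of dimension at least two, and $g$ is any nonzero multiple of a suitable element $g_0\in R_0\setminus\{0\}$.*

The first group comes from Baumslag's construction of finitely presented metabelian groups [Bau73].

### 1.4. Orbit equivalence

Two free probability measure preserving actions are *integrably orbit equivalent* if there is an orbit equivalence between them whose two cocycles have integrable word length.

**Corollary 1.3.** *Suppose $\theta>1/p$, as is the case in Corollary 1.2. Consider a free probability measure preserving action of $G$ in which all finite index subgroups act ergodically, for instance a weakly mixing action. If it is integrably orbit equivalent to a free action of a finitely generated group $\Gamma$, then the two actions are conjugate through an isomorphism $\Gamma\cong G$.*

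### 1.5. Self-couplings

Let $\mathcal A$ be the group of bijections $f\mapsto\lambda(f)+a$ of $R$, where $a\in R$ and $\lambda$ is an additive bijection conjugating some finite index subgroup of $Q$ into $Q$. This group contains $G$. It is countable, since $R$ is a finite module over the span of any finite index subgroup of $Q$.

The results above are deduced from the following one.

**Theorem 1.4 (Self-couplings).** *Under the hypotheses of Theorem 1.1, every $L^r$ coupling $\Omega$ of $G$ with itself admits a measurable map $\alpha\colon\Omega\to\mathcal A$ such that $\alpha(h\omega g)=h\,\alpha(\omega)\,g$ almost everywhere, for all $g,h\in G$.*

We first attach to the cocycle an invertible matrix, its *slope*. Along suitable rays in $Q$, the cocycle converges for the valuations at infinity of $R$. Since $d\ge2$, the limits glue to an element of $R$, and this produces a bijection of $G/Q=R$. The Frobenius map forces this bijection to be affine. Unique continuation then places it in $\mathcal A$.

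### 1.6. Related work

Bowen proved that growth is invariant under integrable measure equivalence, and Austin proved the same for asymptotic cones of nilpotent groups [Aus16]. Together these results give the $L^1$-superrigidity of $\mathbb Z^n$. Delabie, Koivisto, Le Maître and Tessera showed that the isoperimetric profile is an invariant [DKLMT22]. That paper and [DKT25] also construct integrable couplings among lamplighter groups, solvable Baumslag–Solitar groups and lattices in Sol. We know of no earlier $L^1$-superrigid solvable group of exponential growth. For non-amenable groups, see [Fur99, BFS13, HH23].

The analogous problems for quasi-isometries of metabelian groups were posed by Farb and Mosher [FM00]. Genevois and Tessera [GT24] proved that quasi-isometries of lamplighters over one-ended finitely presented groups preserve cosets of the base group, and then exploited squares of such cosets. Section 5 has the same outline, with different proofs.

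Several other ideas are borrowed.

- Dilating a relation by the Frobenius map goes back to Ledrappier [Led78]. The resulting failure of higher order mixing is used for isomorphism rigidity in [Bha03].
- The operators of Lemma 2.2 are of the kind used by Derksen [Der07].
- The dimension count in Proposition 3.3 belongs to the theory of Bieri and Groves [BG84].
- Proposition 4.1 is related to Shalom's property $H_T$ [Sha04].
- Lemma 6.1 is a discrete form of the classical Sobolev trace inequality.
- The passage from Theorem 1.4 to Theorem 1.1 is Furman's argument [Fur99], in the form developed in [Kid11, BFS13]. We include it for completeness.

### 1.7. Organization of the paper

Sections 2 and 3 are algebraic. They treat valuations at infinity, thickness, and unique continuation. Section 4 constructs the slope of a self-coupling, and Section 5 the affine bijection of $R$. Theorem 1.4 is proved in Section 6, and the remaining statements in Section 7.

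### Basic notations

Let $k\subset R$ be the finite field spanned by the torsion subgroup of $Q$. We fix a complement $\{t^z: z\in\mathbb Z^n\}$ of the torsion, and write $[q]\in\mathbb Z^n$ for the class of $q\in Q$. Thus $R=\sum_z kt^z$ and $Q/Q^p=\mathbb Z^n/p\mathbb Z^n$.

The standard basis of $\mathbb Z^n$ is $\varepsilon_1,\dots,\varepsilon_n$, and $B(y,s)$ is a closed Euclidean ball. Elements of $G$ are written $\tau_aq$ and act on $R$ by $f\mapsto a+qf$. Word length is denoted by $|g|$.

Unless stated otherwise, $C$ denotes a positive constant depending only on $R$, $Q$ and our fixed choices. We use freely the pointwise ergodic theorem for $\mathbb Z^n$, and the almost sure and $L^1$ convergence of reverse martingales.

## 2. Valuations at infinity and thickness

This section collects the properties of $R$ used later.

### 2.1. The size function

Let $E=\{\pm\varepsilon_1,\dots,\pm\varepsilon_n\}$. The functions $t^e$, $e\in E$, embed $\operatorname{Spec}R$ as a closed subvariety of $\mathbb A^{2n}_k$. Let $V$ be the normalization of its projective closure, and $H$ the pullback of the hyperplane at infinity. Then $H$ is an ample effective Cartier divisor and $V\setminus H=\operatorname{Spec}R$.

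Denote by $D_1,D_2,\dots$ the components of $H$ and by $v_i$ the order of vanishing along $D_i$. Let $\chi_i$ be the linear form on $\mathbb R^n$ with $\chi_i(z)=v_i(t^z)$. The *size of $f\in R\setminus\{0\}$ at $y\in\mathbb R^n$* is
$$\|f\|_y=\max_i\big(\chi_i(y)-v_i(f)\big).$$
We set $\|0\|_y=0$.

**Lemma 2.1.** *The size is nonnegative and has the following properties.*

1. $\|f+f'\|_y\le\max(\|f\|_y,\|f'\|_y)$, $\ \|qf\|_{y+[q]}=\|f\|_y$, *and* $\|f\|_y\le\|f\|_{y'}+C|y-y'|$.
2. *If $f\neq0$, then* $|y-y'|\le C(\|f\|_y+\|f\|_{y'})$.
3. *At most $\exp(C(s+1)^d)$ elements of $R$ satisfy $\|f\|_y\le s$.*

*Proof.* Put $d_i=D_i\cdot H^{d-1}>0$. For nonzero $f\in R$ we have $\sum d_iv_i(f)\le0$, with equality for units. Hence $\sum d_i\chi_i=0$, and the size is nonnegative. Part (1) follows.

For (2), sum the inequalities $v_i(f)\ge\max(\chi_i(y),\chi_i(y'))-\|f\|_y-\|f\|_{y'}$ with weights $d_i$. This gives
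$$\sum d_i|\chi_i(y-y')|\le C(\|f\|_y+\|f\|_{y'}).$$
The common kernel of the $\chi_i$ is a rational subspace. It is zero, since a function without zeros or poles on $V$ is a root of unity. This proves (2).

For (3), we may assume $|y|\le\sqrt n$ by (1). The elements in question then lie in $H^0(V,\mathcal O(\lceil s+C\rceil H))$, which has dimension $O((s+1)^d)$. ∎

### 2.2. Rescaling by Frobenius

**Lemma 2.2.** *Let $N$ be a power of $p$ and let $f_0\in R$ be nonzero. There is an additive map $\Lambda\colon R\to R$ with $\Lambda(f_0)\ne0$ and*
$$\|\Lambda f\|_y\le N^{-1}\|f\|_{Ny}+C\qquad(f\in R,\ y\in\mathbb R^n).$$

*Proof.* Choose a basis $(b_j)$ of $K$ over $K^p$ and write $f=\sum_j\Lambda_j(f)^pb_j$. The maps $\Lambda_j$ are additive, have no common kernel, and satisfy $\Lambda_j(g^pf)=g\Lambda_j(f)$. Since $R$ is finite over $R^p$, we can rescale the basis so that $\Lambda_j(R)\subset R$.

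The valuation ring of $v_i$ is also finite over its subring of $p$-th powers. Thus $v_i\circ\Lambda_j$ is bounded below on it, and $v_i(\Lambda_jf)\ge v_i(f)/p-C'$ on $K$.

Any composition $\Lambda$ of $\log_pN$ of these maps therefore satisfies $v_i(\Lambda f)\ge v_i(f)/N-2C'$. Some such composition does not kill $f_0$. ∎

### 2.3. Thickness

**Lemma 2.3.** *If $\theta>1/p$, then $Q$ is of general type.*

*Proof.* Otherwise, after saturating the offending subgroup, we have $Q=Q_1\times\langle q\rangle$ with $q$ transcendental over $\mathbb F_p(Q_1)$. Then $R=\bigoplus_jq^j\,\mathbb F_p[Q_1]$. A nonzero form vanishing on all summands with $j\ne0$ sees a proportion at most $1/p$ of the cosets. ∎

Put $b=\theta p^n$ and $\delta=\log_pb$. The hypothesis $\theta>p^{-r}$ reads $\delta>n-r$. The *support* of an additive map $\lambda\colon R\to R$ is
$$\operatorname{supp}\lambda=\{z\in\mathbb Z^n:\lambda(kt^z)\ne0\}.$$

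**Lemma 2.4.** *Let $z_0\in\operatorname{supp}\lambda$ and $\sigma\ge1$. There is $S\subset\operatorname{supp}\lambda\cap B(z_0,\sigma)$ such that $|S|\ge\sigma^\delta/C$ and $|S\cap B(y,h)|\le Ch^\delta$ for all $y$ and all $h\ge1$.*

*Proof.* If fewer than $b$ cosets of $Q^p$ are removed, the others span $R$. There are finitely many ways to remove them. So there is $C_0$ such that, in every case, $k$ lies in the span of the remaining $kt^z$ with $|z|\le C_0$. Consequently, a support containing $0$ contains $b$ points of $B(0,C_0)$ which are distinct modulo $p$.

We may assume $z_0=0$. Choose $b$ such points for $\lambda$. For each of them, say $z$, repeat with the map $f\mapsto\lambda(t^zf^p)$, whose support is $\{y:z+py\in\operatorname{supp}\lambda\}$. After $j$ rounds we get $b^j$ distinct points
$$z^{(0)}+pz^{(1)}+\dots+p^{j-1}z^{(j-1)}\in\operatorname{supp}\lambda\cap B(0,C_0p^j).$$

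Once the first $i$ digits are fixed, different continuations give different tails $z^{(i)}+pz^{(i+1)}+\cdots$. A ball of radius $p^i$ allows at most $C$ values of the tail. It thus contains at most $Cb^i$ of our points. Take $j$ maximal with $C_0p^j\le\sigma$, or $S=\{0\}$ if there is no such $j\ge0$. ∎

## 3. Unique continuation

In this section $Q$ is of general type and $L\in\mathrm{GL}_n(\mathbb R)$ is fixed.

### 3.1. Statement of the theorem

For an integer $s\ge1$, let $\mathcal M_s$ be the set of measures $\kappa$ on $\mathbb Z^n\cap B(0,s)$ with $\kappa(B(y,h))\le(h/s)^\delta$ for all $y$ and all $h\ge1$. These have mass at most one. For $F\colon\mathbb Z^n\to[0,\infty)$, put
$$\mathcal N_s(F)=\sup_{\kappa\in\mathcal M_s}\int\min(F/s,1)\,d\kappa .$$
This quantity is subadditive in $F$. The *width* of an additive map $\lambda\colon R\to R$ is the function
$$w_\lambda(z)=\max_{c\in k}\|\lambda(ct^z)\|_{Lz}.$$

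**Theorem 3.1 (Unique continuation).** *Let $\eta(s)\to0$ as $s\to\infty$. There is $s_0=s_0(L,\eta)$ with the following property. If $\lambda\colon R\to R$ is additive, $\mathcal N_s(w_\lambda)\le\eta(s)$ for all $s$, and $\operatorname{supp}\lambda$ misses $B(0,s_0)$, then $\lambda=0$.*

We first treat functions of bounded width, and then reduce to that case by rescaling.

### 3.2. Bounded solutions

Let $Z\le\mathbb Z^n$ be a subgroup and $J$ an ideal of the group ring $\mathbb F_p[Z]$. A function $\nu\colon Z\to R$ is a *solution of $J$* if
$$\sum_zc_z\nu(y+z)=0\qquad\text{for all }y\in Z\text{ and all }\sum_zc_zz\in J.$$
It is *bounded by $A$* on a set if $\|\nu(y)\|_{Ly}\le A$ there. A *half-space solution* is a bounded solution with $\nu(0)\neq0$ which vanishes on $\{\chi>0\}$, for some nonzero homomorphism $\chi\colon Z\to\mathbb R$.

For $z\in Z$, choose a lattice point $z'$ nearest to $Lz$, and set $\nu^z(y)=t^{-z'}\nu(z+y)$. This operation preserves solutions and increases bounds by at most $C$.

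**Lemma 3.2.** *Let $\nu_j$ be nonzero solutions of $J$, let $o_j\in Z\otimes\mathbb R$, and let $h_j$ be the distance from $o_j$ to $\{\nu_j\ne0\}$. Suppose $h_j\to\infty$ and the $\nu_j$ are uniformly bounded on $B(o_j,2h_j)$. Then $J$ has a half-space solution.*

*Proof.* Let $z_j$ realize the distance. The functions $\nu_j^{z_j}$ are uniformly bounded on $B(0,h_j)$. By Lemma 2.1(3), along a subsequence they are eventually constant at each point. The limit is a bounded solution, nonzero at $0$. We may assume $(o_j-z_j)/h_j\to e$. The limit then vanishes on $\{\langle e,\cdot\rangle>0\}$. ∎

Let $I$ be the kernel of the map $\mathbb F_p[\mathbb Z^n]\to R$, $z\mapsto t^z$.

**Proposition 3.3.** *The ideal $I$ has no half-space solution.*

*Proof.* Call $(Z,J)$ *admissible* if $J$ has a nonzero bounded solution and
$$\dim\mathbb F_p[Z]/J\le\operatorname{rk}Z-(n-d).$$
The pair $(\mathbb Z^n,I)$ satisfies this inequality. The proposition thus follows from two claims.

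*Claim 1. If an admissible pair has a half-space solution, then there is an admissible pair of smaller rank.*

Let $\nu$ and $\chi$ be as in the definition. Write $Z=Z'\oplus Z''$ with $Z'=\ker\chi$. Let $J'$ consist of the $f\in\mathbb F_p[Z']$ such that $f+g\in J$ for some $g$ supported in $\{\chi>0\}$. This is an ideal, and $\nu|_{Z'}$ is a nonzero bounded solution of it.

Suppose $W\subset Z'$ is linearly independent modulo $J'$. Then $W+Z''$ is linearly independent modulo $J$. Indeed, take a nontrivial relation $\sum_{z\in Z''}zf_z\in J$ with each $f_z$ supported on $W$. Since $\chi$ is injective on $Z''$, the nonzero $f_z$ with $\chi(z)$ minimal lies in $J'$, which is impossible.

The Krull dimension of either quotient ring is the growth degree of the span of the monomials in $B(0,s)$. Hence
$$\dim\mathbb F_p[Z']/J'+\operatorname{rk}Z''\le\dim\mathbb F_p[Z]/J,$$
and $(Z',J')$ is admissible.

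*Claim 2. An admissible pair $(Z,J)$ of minimal rank has rank $n$.*

The solutions bounded by a given $A$ form a group, and we show that it is finite. They have only finitely many restrictions to any ball. If the group were infinite, it would contain nonzero elements vanishing on arbitrarily large balls about $0$. Lemma 3.2 and Claim 1 would then contradict minimality.

Fix a nonzero bounded solution $\nu$ and $z\in Z$. Two of the functions $\nu^{jz}$, $j\ge0$, must coincide. So $\nu(y+hz)=t^w\nu(y)$ for all $y$, for some $h\ge1$ and $w\in\mathbb Z^n$. Iterating this identity and using Lemma 2.1(2) gives $w=hLz$.

There is therefore a finite index subgroup $Z_0\le Z$ with $LZ_0\subset\mathbb Z^n$ and $\nu(y+z)=t^{Lz}\nu(y)$ for $z\in Z_0$. As $R$ is a domain, the homomorphism $z\mapsto t^{Lz}$ kills $J\cap\mathbb F_p[Z_0]$. So the group $\{t^{Lz}:z\in Z_0\}$ generates a field of transcendence degree at most $\operatorname{rk}Z-(n-d)$.

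This group has the same rank as $Z$. If that rank were less than $n$, adjoining $n-1-\operatorname{rk}Z$ independent elements would give a subgroup of rank $n-1$ and transcendence degree at most $d-1$. This contradicts general type. ∎

### 3.3. Proof of Theorem 3.1

Suppose the theorem fails, and fix an integer $T\ge1$. We can find a nonzero $\lambda$ satisfying the width bounds whose support is at an arbitrarily large distance $\sigma$ from $0$. Let $N$ be the power of $p$ such that $h=\sigma/N$ lies in $[T,pT)$, and let $s=\lceil8\sigma\rceil$.

Apply Lemma 2.4 at a support point of norm $\sigma$ to obtain a set $S$. For $y\in\mathbb Z^n\cap B(0,6h)$, the uniform probability measure on $S+Ny$ belongs to $C\mathcal M_s$. So the proportion of $z\in S$ with $w_\lambda(z+Ny)>N$ is at most
$$C(s/N)\,\eta(s)\le C'T\eta(s).$$
There are $O(T^n)$ values of $y$. If $\sigma$ is large enough, some $z_1\in S$ therefore satisfies $w_\lambda(z_1+Ny)\le N$ for all of them.

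Choose $c\in k$ with $\lambda(ct^{z_1})\ne0$, and a lattice point $z_2$ nearest to $Lz_1$. Apply Lemma 2.2 to $f_0=t^{-z_2}\lambda(ct^{z_1})$, and put
$$\nu(y)=\Lambda\big(t^{-z_2}\lambda(ct^{z_1+Ny})\big).$$
Raising relations to the power $N$ shows that $\nu$ is a solution of $I$. We have $\nu(0)\ne0$, and $\nu$ is bounded on $B(0,6h)$ by a constant independent of $T$.

Let $o=-z_1/N$. Then $|o|\le2h$, and $\nu(y)=0$ when $|y-o|<h$. The distance $h'$ from $o$ to $\{\nu\ne0\}$ thus lies in $[h,2h]$, and $B(o,2h')\subset B(0,6h)$. Letting $T\to\infty$, Lemma 3.2 gives a half-space solution of $I$. This contradicts Proposition 3.3. ∎

## 4. The slope of a self-coupling

In Sections 4–6 we assume the hypotheses of Theorem 1.4.

Let $X\subset\Omega$ be a fundamental domain for the left action, with normalized measure $\mu$ and $L^r$ cocycle $\varphi$. We have $\varphi_x(gg')=\varphi_x(g)\varphi_{x\cdot g}(g')$. Write
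$$\varphi_x(g)=\tau_{P_x(g)}M_x(g),\qquad\beta_x(g)=[M_x(g)],$$
with $P_x(g)\in R$ and $M_x(g)\in Q$.

Expanding $\varphi_{x\cdot g}(g')$ as a word shows that $P_x(gg')-P_x(g)$ is a $k$-linear combination of monomials $t^w$ with
$$|w-\beta_x(g)|\le C|\varphi_{x\cdot g}(g')|.\tag{4.1}$$
The same bound holds for $|\beta_x(gg')-\beta_x(g)|$.

Let $\pi$ be the isometric representation $(\pi(g)F)(x)=F(x\cdot g)$ on $L^1(X;\mathbb R^n)$. Then $\beta(gg')=\beta(g)+\pi(g)\beta(g')$.

### 4.1. Existence of the slope

**Proposition 4.1.** *There is a $G$-invariant integrable map $x\mapsto L_x\in\mathrm{Mat}_n(\mathbb R)$ such that, for all $z\in\mathbb Z^n$, we have $\beta_x(t^{jz})/j\to L_xz$ almost everywhere and in $L^1$.*

*Proof.* The limit $\sigma_z$ exists by the ergodic theorem. For commuting $g,g'$ we have
$$(1-\pi(g))\beta(g')=(1-\pi(g'))\beta(g).\tag{4.2}$$
Taking $g\in Q$ and $g'=t^{jz}$ shows that $\sigma_z$ is $Q$-invariant. The cocycle identity then shows that it is additive in $z$.

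It remains to show that $\sigma=\sigma_z$ is fixed by each $\tau_a$. Put $g_j=t^{jz}\tau_at^{-jz}$. Then
$$\beta(g_j)=(1-\pi(g_j))\beta(t^{jz})+\pi(t^{jz})\beta(\tau_a).\tag{4.3}$$
The $g_j$ commute. By (4.2) and (4.3), for fixed $i$ we have $(1-\pi(g_i))(1-\pi(g_j))\sigma\to0$ in $L^1$ as $j\to\infty$.

Let $\mathsf E_j$ be the average over the group $\langle g_j\rangle$, which has order at most $p$. It follows that $(1-\mathsf E_i)(1-\mathsf E_j)\sigma\to0$. By $Q$-invariance of $\sigma$, the number $\epsilon=\|(1-\mathsf E_j)\sigma\|_{L^1}$ does not depend on $j$.

Suppose $\epsilon>0$. Choose $j_1<j_2<\cdots$ such that, for every $l$,
$$\sum_{i<l}\|(1-\mathsf E_{j_i})(1-\mathsf E_{j_l})\sigma\|_{L^1}\le\epsilon/2 .$$
Consecutive terms of the reverse martingale $\mathsf E_{j_1}\cdots\mathsf E_{j_l}\sigma$ are then at distance at least $\epsilon/2$. This contradicts its convergence. ∎

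We record two consequences. For fixed $y\in\mathbb Z^n$, almost surely,
$$|\beta_x(t^{jy})-jL_xy|+|\varphi_{x\cdot t^{jy}}(t^y)|=o(j).\tag{4.4}$$
For fixed $a\in R$, as $|z|\to\infty$,
$$\|\beta(t^z)-Lz\|_{L^1}=o(|z|),\qquad\|\beta(\tau_{t^za})\|_{L^1}=o(|z|).\tag{4.5}$$
The first estimate in (4.5) follows by splitting $z$ into coordinates. The second follows from the first, from (4.3), and from the $G$-invariance of $L$.

### 4.2. Invertibility of the slope

We use the edge-isoperimetric inequality [Har64]: a set $S$ of vertices of a hypercube spans at most $\frac12|S|\log_2|S|$ edges.

**Proposition 4.2.** *The matrix $L_x$ is almost surely invertible.*

*Proof.* Suppose not. Restrict $\mu$ to an invariant set of positive measure on which $L$ is singular and bounded, and renormalize. The constants $C_1,C_2,C_3$ below may depend on this bound.

Let $A$ be a positive integer. Restricting further, we may assume that a fixed nonzero $z_1\in\mathbb Z^n$ satisfies $|L_xz_1|\le1/A$. Choose $z_2,\dots,z_d$ among the $\varepsilon_i$ so that $t^{z_1},\dots,t^{z_d}$ are algebraically independent. For a large integer $s$, let
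$$W=\Big\{\sum_ij_iz_i:\ 0\le j_1<As,\quad 0\le j_2,\dots,j_d<s\Big\}.$$
The sums of distinct monomials $t^z$, $z\in W$, are the vertices of a hypercube in $R$ of dimension $D=As^d$.

Let $Y$ be a fundamental domain for the right action. Choose a finite set $F\subset G$ such that $X_F=X\cap YF$ has measure greater than $0.95$. For given $x$ and $h$, at most $|F|$ elements $g$ satisfy $\varphi_x(g)=h$ and $x\cdot g\in X_F$, because these conditions imply $h^{-1}xg\in YF$.

Call an edge $\{a,a'\}$ of the hypercube, with $a'=a+t^z$, *short* for $x$ if $x\cdot\tau_a$ and $x\cdot\tau_{a'}$ lie in $X_F$ and
$$|\beta_x(\tau_{a'})-\beta_x(\tau_a)|+\|P_x(\tau_{a'})-P_x(\tau_a)\|_{\beta_x(\tau_a)}\le C_1s .$$

The identity $\tau_{t^z}=t^z\tau_1t^{-z}$ gives a path from $\tau_a$ to $\tau_{a'}$. It consists of $2d$ straight segments, with steps $t^{\pm z_i}$, and one step $\tau_1$. By (4.4) and invariance of $\mu$, the following holds with probability $1-o(1)$, uniformly in the edge: the image of every step has length at most $s$, and on every segment the increments of $\beta$ differ by at most $s$ from those prescribed by $L$.

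Now $|L(j_iz_i)|=O(s)$, independently of $A$. So (4.1) and Lemma 2.1(1) give a constant $C_1$, independent of $A$, such that for large $s$ every edge is short with probability at least $3/4$. Fix $x$ for which at least three quarters of the edges are short.

Tile $\mathbb R^n$ by cubes of side $4nC_1s$, with a random offset. The two values of $\beta_x$ on a short edge are separated with probability at most $1/4$. For some offset, at least half of all edges are therefore short and not separated.

Consider a connected component of the graph formed by these edges. On it, $\beta_x$ stays in one cube, with center $y$, say. By the ultrametric inequality, any two values of $P_x$ on the component differ by an element of size at most $C_2s$ at $y$. By Lemma 2.1(3) and the multiplicity bound $|F|$, the component has at most $2^{C_3s^d}$ vertices for large $s$. Here $C_3$ is independent of $A$.

The edge-isoperimetric inequality gives
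$$\tfrac12D\,2^{D-1}\le\tfrac12\,2^DC_3s^d,$$
that is, $A\le2C_3$. Since $A$ was arbitrary, this is a contradiction. ∎

## 5. The affine map attached to a self-coupling

In this section we construct an equivariant family of affine bijections of $R=G/Q$.

### 5.1. Gluing the limits at infinity

We use the lemma of Enriques–Severi–Zariski [Har77, III.7.8] in the following form. Since $V$ is normal and projective of dimension at least two, and $H$ is ample,
$$H^1(V,\mathcal O(-jH))=0\quad\text{for all large }j.$$
This follows from the cited statement by extending the perfect field $k$ to its algebraic closure and using a very ample multiple of $H$.

**Proposition 5.1.** *There is a measurable map $u\colon X\to R$ with $u(x)=\varphi_x(q)\big(u(x\cdot q)\big)$ almost surely, for all $q\in Q$.*

*Proof.* For $e\in E$, let $U_e\subset V$ be the chart where the homogeneous coordinate $t^e$ does not vanish. These charts cover $V$, and $t^{-e}$ is an equation of $H$ on $U_e$.

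By normality, $t^w$ is regular on $U_e\cap U_{e'}$ whenever $w$ lies in the cone generated by $E-e$ and $E-e'$. The convex hull of $E$ contains $B(0,c)$, where $c=1/\sqrt n$. Hence this cone contains the $ch$-neighborhood of the segment $[-he,-he']$, for every $h>0$. We deduce the following, where $e=e'$ is allowed.

$(*)$ *If $w$ is within $ch/2$ of $[-he,-he']$, then $t^w$ is a section of $\mathcal O(-\lfloor ch/2\rfloor H)$ on $U_e\cap U_{e'}$.*

By Proposition 4.2, there are an integer $T\ge1$ and points $y_e\in\mathbb Z^n$ with $|L_xy_e+Te|\le cT/4$. Dividing $X$ into countably many invariant pieces, we may assume that they do not depend on $x$. Put $f_{e,j}=P_x(t^{jy_e})$ and $j'=\lfloor cTj/2\rfloor$.

By (4.1), (4.4) and $(*)$, the difference $f_{e,j+1}-f_{e,j}$ is a section of $\mathcal O(-j'H)$ on $U_e$ for all large $j$. In particular, there is $l=l(x)\ge0$ such that every $f_{e,j}$ is a section of $\mathcal O(lH)$ on $U_e$. Fix $e_0$ such that $U_{e_0}$ meets $D_1$. Then $f_{e_0,j}$ converges in the $v_1$-adic completion of $K$. We call the limit $u(x)$.

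We show that $u(x)\in R$. Join $jy_e$ to $jy_{e'}$ by $j$ steps equal to $y_{e'}-y_e$. By (4.1), (4.4), $(*)$ and invariance of $\mu$, with probability tending to one,
$$f_{e,j}-f_{e',j}\in H^0(U_e\cap U_{e'},\mathcal O(-j'H))\quad\text{for all }e,e' .$$
Almost surely this holds for infinitely many $j$. For these $j$, the $f_{e,j}$ glue to a global section of $\mathcal O(lH)/\mathcal O(-j'H)$. For large $j$ this section lifts to an element $u_j$ of the finite set $H^0(V,\mathcal O(lH))\subset R$. Since $v_1(f_{e_0,j}-u_j)\ge j'$, a value taken by infinitely many $u_j$ equals $u(x)$.

Finally, let $q\in Q$ and $q_j=t^{jy_{e_0}}$. Apply both sides of $\varphi_x(q)\varphi_{x\cdot q}(q_j)=\varphi_x(q_j)\varphi_{x\cdot q_j}(q)$ to $0\in R$:
$$\varphi_x(q)\big(P_{x\cdot q}(q_j)\big)=P_x(q_j)+M_x(q_j)P_{x\cdot q_j}(q).$$
By $(*)$, we have $v_1(M_x(q_j))\to\infty$. The law of $P_{x\cdot q_j}(q)$ does not depend on $j$. The last term thus tends to zero in probability, and the limit is the required identity. ∎

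Define $\alpha_x\colon R\to R$ by $\alpha_x(g(0))=\varphi_x(g)(u(x\cdot g))$. This is well defined because $Q$ is the stabilizer of $0$. It satisfies
$$\alpha_x\circ g=\varphi_x(g)\circ\alpha_{x\cdot g}.\tag{5.1}$$
Setting $\alpha(hx)=h\circ\alpha_x$ extends $\alpha$ to $\Omega$, with $\alpha(h\omega g)=h\alpha(\omega)g$. To prove Theorem 1.4, it remains to show that $\alpha_x\in\mathcal A$.

### 5.2. Bijectivity and additivity

**Proposition 5.2.** *The map $\alpha_x$ is almost surely bijective.*

*Proof.* Exchanging the two actions gives maps $\alpha'(\omega)\colon R\to R$ with $\alpha'(h\omega g)=g^{-1}\alpha'(\omega)h^{-1}$. The composition $\iota_x=\alpha'(x)\alpha(x)$ satisfies $\iota_{x\cdot g}=g^{-1}\iota_xg$.

The law of $\iota_x(0)$ is thus a $Q$-invariant probability measure on $R$. Nonzero elements have infinite $Q$-orbits, so $\iota_x(0)=0$. Hence $\iota_x(g(0))=g(\iota_{x\cdot g}(0))=g(0)$ for all $g$. The other composition is treated symmetrically. ∎

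**Proposition 5.3.** *The map $\lambda_x=\alpha_x-\alpha_x(0)$ is almost surely additive.*

*Proof.* Write $\partial_a\alpha(f)=\alpha(f+a)-\alpha(f)$. For $g=\tau_fq$, equation (5.1) gives
$$\|\partial_{qa}\alpha_x(f)\|_{\beta_x(g)}=\|\partial_a\alpha_{x\cdot g}(0)\|_0 .$$
The law of the right side does not depend on $g$.

Fix $a,a'\in R$, and consider the second difference $\Delta_z=\partial_a\partial_{t^za'}\alpha_x(0)$. It has two expressions:
$$\Delta_z=\partial_a\alpha_x(t^za')-\partial_a\alpha_x(0)=\partial_{t^za'}\alpha_x(a)-\partial_{t^za'}\alpha_x(0).$$
By (4.5), the first gives $\|\Delta_z\|_0=o(|z|)$ in probability, and the second gives $\|\Delta_z\|_{Lz}=o(|z|)$ in probability. Since $L$ is invertible, Lemma 2.1(2) shows that $\mu(\Delta_z\ne0)\to0$ as $|z|\to\infty$. By (5.1), this probability is unchanged if the second difference is taken at another fixed point of $R$.

Since $n>d$, there is a relation $1=\sum_{i=1}^lt^{z_i}$ with all $z_i\ne0$, repetitions being allowed. Thus $a'=\sum_it^{Nz_i}a'$ for every power $N$ of $p$. Telescoping gives
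$$\partial_a\partial_{a'}\alpha_x(0)=\sum_{i=1}^l\partial_a\partial_{t^{Nz_i}a'}\alpha_x\Big(\sum_{j<i}t^{Nz_j}a'\Big).$$
Each of the $l$ terms vanishes with probability tending to one as $N\to\infty$. So the left side vanishes almost surely. ∎

Taking linear parts in (5.1), we obtain
$$\lambda_x(qf)=M_x(g)\,\lambda_{x\cdot g}(f)\qquad(g=\tau_aq).\tag{5.2}$$

## 6. Proof of Theorem 1.4

We estimate the width of $\lambda_x$ and then apply Theorem 3.1. The inequality $\delta>n-r$ enters here.

### 6.1. A trace inequality

For a function $F$ on $\mathbb Z^n$, put $|\nabla F|(z)=\max_{e\in E}|F(z+e)-F(z)|$.

**Lemma 6.1.** *Let $F\colon\mathbb Z^n\to[0,\infty)$ satisfy*
$$\sum_{|z|\le s}|\nabla F|(z)^r=O(s^n),\qquad\sum_{|z|\le s}\min(F(z),s)=o(s^{n+1}).$$
*Then $\mathcal N_s(F)\to0$.*

*Proof.* Constants here may depend on $F$. Let $F_j$ be the function obtained by averaging $\min(F,s)$ over dyadic cubes of side $2^j$. On a dyadic cube $\square$ of side $2^{j+1}\le s$, the discrete Poincaré inequality gives
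$$|F_j-F_{j+1}|^r\le C\,2^{j(r-n)}\sum_{\square}|\nabla F|^r .$$
For $\kappa\in\mathcal M_s$ we have $\kappa(\square)\le C(2^j/s)^\delta$. Summing over cubes and using Hölder's inequality yields
$$\int|F_j-F_{j+1}|\,d\kappa\le Cs\,(2^j/s)^\gamma,\qquad\gamma=1-\frac{n-\delta}r>0 .$$

Fix $0<\epsilon<1$ and choose $j$ with $\epsilon s/2<2^j\le\epsilon s$. By the second hypothesis, $F_j=o(s)$ uniformly on $B(0,s)$. Hence $\int F_0\,d\kappa\le Cs\epsilon^\gamma+o(s)$, uniformly in $\kappa$. Since $\epsilon$ is arbitrary, the lemma follows. ∎

### 6.2. The width estimate

Let $\ell(x)$ be the maximum of $|\varphi_x(g)|$ over $g=t^e$ ($e\in E$) and $g=\tau_c$ ($c\in k$). Then $\ell\in L^r$. Put $\psi_x(z)=\beta_x(t^z)-L_xz$ and
$$F_x(z)=\|\lambda_x(1)\|_0+\|u(x\cdot t^z)\|_0+\ell(x\cdot t^z)+|\psi_x(z)| .$$

**Lemma 6.2.** *Almost surely, $\mathcal N_s(F_x)\to0$.*

*Proof.* We check the hypotheses of Lemma 6.1. By Proposition 5.1 and (4.1), neighbors $z,z'$ satisfy
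$$|F_x(z)-F_x(z')|\le C\big(\ell(x\cdot t^z)+\ell(x\cdot t^{z'})+\|L_x\|\big).$$
The ergodic theorem applied to $\ell^r$ gives the first hypothesis.

We check the second term by term. The first term of $F_x$ is constant. The next two have the form $\xi(x\cdot t^z)$ with $\xi$ finite. For them, apply the ergodic theorem to the bound $\min(\xi,s)\le A+s\mathbf 1_{\xi>A}$ and let $A\to\infty$.

For the cocycle $\psi$, fix $j\ge1$. Split $z\in[-s,s]^n$ into coordinates, and each coordinate into blocks of length $j$. With $z^{<i}=(z_1,\dots,z_{i-1},0,\dots,0)$ and $x_{i,h}=x\cdot t^{z^{<i}+h\varepsilon_i}$, we get
$$|\psi_x(z)|\le\sum_{i=1}^n\Big(\sum_{|h|\le s/j}|\psi_{x_{i,hj}}(j\varepsilon_i)|+\sum_{|h-z_i|\le j}|\psi_{x_{i,h}}(\varepsilon_i)|\Big).$$
Average over $z$ and divide by $s$. Apply the ergodic theorem for the subgroups $\mathbb Z^{i-1}\times j\mathbb Z$ and $\mathbb Z^i$. The second sums contribute zero in the limit. The upper limit is therefore bounded by a function of integral at most $2\sum_i\|\psi(j\varepsilon_i)\|_{L^1}/j$. This tends to zero as $j\to\infty$, by Proposition 4.1. ∎

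**Proposition 6.3.** *Let $w_x$ be the width of $\lambda_x$ with respect to $L_x$. Almost surely, $\mathcal N_s(w_x)\to0$.*

*Proof.* Let $a\in R$, $c\in k$ and $g=\tau_at^z$. By (5.2) and the definition of $\alpha$,
$$\|\lambda_x(ct^z)\|_{\beta_x(g)}=\|\lambda_{x\cdot g}(c)\|_0\le C\ell(x\cdot g)+\|u(x\cdot g)\|_0+\|u(x\cdot g\tau_c)\|_0 .$$
Here $g\tau_c=\tau_{a+ct^z}t^z$ and $\beta_x(g)-L_xz=\beta_x(\tau_a)+\psi_{x\cdot\tau_a}(z)$.

Since $\lambda_x(1)\ne0$, equation (5.2) and Lemma 2.1(2) give
$$|\beta_x(\tau_a)|\le C\big(\|\lambda_x(1)\|_0+\|\lambda_{x\cdot\tau_a}(1)\|_0\big).$$
Combining these estimates, we find
$$\|\lambda_x(ct^z)\|_{L_xz}\le C\big(\|\lambda_x(1)\|_0+F_{x\cdot\tau_a}(z)+F_{x\cdot\tau_{a+ct^z}}(z)\big).$$

Let $R_s=\sum_{|z|\le s}kt^z$, a finite group. For $|z|\le s$, translation by $ct^z$ permutes $R_s$. Truncate the last inequality at $s$, average over $a\in R_s$, sum over $c$, and integrate against $\kappa\in\mathcal M_s$. This gives
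$$\mathcal N_s(w_x)\le\frac{C\|\lambda_x(1)\|_0}s+\frac C{|R_s|}\sum_{a\in R_s}\mathcal N_s(F_{x\cdot\tau_a}).$$

Put $\xi_j(x)=\sup_{s\ge j}\mathcal N_s(F_x)\le1$. The averages of $\xi_j$ over the groups $R_s$ form a reverse martingale. Its limit is the conditional expectation of $\xi_j$ on the $R$-invariant sets. So $\limsup_s\mathcal N_s(w_x)$ has integral at most $C\int\xi_j\,d\mu$, for every $j$. By Lemma 6.2, this bound tends to zero. ∎

### 6.3. End of the proof

By Egorov's theorem, $X$ is, up to a null set, a countable union of sets $X'$ on each of which $\mathcal N_s(w_x)\le\eta(s)$ for some function $\eta\to0$. Fix one of them.

For each $s$, the restriction $\lambda_x|_{R_s}$ takes countably many values. By Poincaré recurrence, almost every $x\in X'$ has the following property. For all $s$ and $i$, there is $j\ge1$ such that $x'=x\cdot t^{j\varepsilon_i}$ lies in $X'$ and $\lambda_{x'}=\lambda_x$ on $R_s$.

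Take $s\ge s_0(L_x,2\eta)$. Since $L_{x'}=L_x$, Theorem 3.1 applies to $\lambda_x-\lambda_{x'}$ and shows that $\lambda_x=\lambda_{x'}$. By (5.2), $\lambda_x$ conjugates $t^{j\varepsilon_i}$ to an element of $Q$. This holds for each $i$, so $\alpha_x\in\mathcal A$. ∎

## 7. Superrigidity

We now derive the remaining statements of the introduction.

### 7.1. Proof of Theorem 1.1

We first note that an element of $\mathcal A$ with finite $G$-conjugacy class is trivial. Indeed, it commutes with a finite index subgroup of $G$, and every point of $R$ is the unique fixed point of some element of that subgroup. As $\mathcal A$ is countable, every finite measure on $\mathcal A$ invariant under $G$-conjugation is therefore supported at $1$.

Let $\Sigma$ be an $L^r$ coupling of $G$ and $\Gamma$. The quotient $\Omega$ of $\Sigma\times\Sigma$ by the diagonal action of $\Gamma$ is a self-coupling of $G$. Its cocycles are obtained by composing the two cocycles of $\Sigma$, evaluated at independent points. By Minkowski's inequality, the $L^r$ norm of the word length of a cocycle at $\gamma$ is $O(|\gamma|)$. Hence $\Omega$ is $L^r$.

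Theorem 1.4 gives a map $\Psi\colon\Sigma^2\to\mathcal A$ with
$$\Psi(g\omega\gamma,g'\omega'\gamma)=g\,\Psi(\omega,\omega')\,g'^{-1}.$$
Consider the map
$$(\omega_1,\omega_2,\omega_3)\mapsto\Psi(\omega_1,\omega_3)\Psi(\omega_2,\omega_3)^{-1}\Psi(\omega_1,\omega_2)^{-1}.$$
It is invariant under the diagonal action of $\Gamma$, and under $G$ acting on each of the last two coordinates. The corresponding quotient of $\Sigma^3$ has finite measure. The action of $G$ on the first coordinate preserves this measure and conjugates the values of the map. So the map equals $1$ almost everywhere.

Fix a generic $\omega_3$ and set $\Phi(\omega)=\Psi(\omega,\omega_3)$. Then $\Psi(\omega_1,\omega_2)=\Phi(\omega_1)\Phi(\omega_2)^{-1}$. By $\Gamma$-invariance of $\Psi$, the element $\rho(\gamma)=\Phi(\omega)^{-1}\Phi(\omega\gamma)$ is almost everywhere independent of $\omega$. We obtain a homomorphism $\rho\colon\Gamma\to\mathcal A$ with
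$$\Phi(g\omega\gamma)=g\,\Phi(\omega)\,\rho(\gamma).$$
After translating $\Phi$ on the right and conjugating $\rho$, we may assume that $\Sigma_0=\Phi^{-1}(1)$ has positive measure.

The $G$-translates of $\Sigma_0$ are disjoint, so $m(\Sigma_0)<\infty$. The group $\ker\rho$ preserves $\Sigma_0$ and has a fundamental domain, so it is finite.

The sets $\Phi^{-1}(g\rho(\Gamma))$, for $g\in G/(G\cap\rho(\Gamma))$, are disjoint and have the same positive measure in $\Sigma/\Gamma$. Hence $G\cap\rho(\Gamma)$ has finite index in $G$. Symmetrically, it has finite index in $\rho(\Gamma)$. Thus $\Gamma$ is virtually isomorphic to $G$. ∎

### 7.2. Proof of Corollary 1.3

The orbit equivalence gives an integrable coupling $\Sigma$ such that $\Sigma/\Gamma$ and $G\backslash\Sigma$ are the two given actions and have the same measure. By Lemma 2.3, the previous proof applies, and we keep its notation.

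The finite index subgroup $G\cap\rho(\Gamma)$ preserves the image of $\Phi^{-1}(\rho(\Gamma))$ in $\Sigma/\Gamma$. By ergodicity, $\Phi$ takes its values in $\rho(\Gamma)$, and so $G\subset\rho(\Gamma)$. Comparing the two covolumes gives
$$\frac{m(\Sigma_0)}{|\ker\rho|}=[\rho(\Gamma):G]\;m(\Sigma_0).$$
So $\rho$ is an isomorphism onto $G$, and $\Sigma_0$ is a fundamental domain for both groups. Both actions are identified with the action $\omega\mapsto\rho(\gamma)\omega\gamma^{-1}$ on $\Sigma_0$. ∎

### 7.3. Proof of Corollary 1.2

The groups are metabelian. They contain $\mathbb F_p\wr\mathbb Z$, so they have exponential growth. By Theorem 1.1 and Lemma 2.3, superrigidity will follow from $\theta>1/p$.

*Thickness in case (1).* The ring $\mathbb F_2[x^{\pm1},(1+x)^{-1}]$ is free over its subring of squares, with basis $1,x$. The elements $1$, $x$, $1+x$, $x(1+x)$ have coordinates
$$(1,0),\quad(0,1),\quad(1,1),\quad(x^2,1).$$
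All their $2\times2$ minors are units, so any two of them form a basis. The same holds for $y$.

Arrange the sixteen cosets of $Q^2$ in a $4\times4$ array accordingly. A linear form which kills two cosets in a row or a column kills all four. A nonzero form therefore sees three cosets in some row, and three in each of the corresponding columns. Thus $\theta\ge9/16$.

*Thickness in case (2).* Choose a finite $\mathbb F_p$-subspace $W\subset R_0$ which contains $1$, generates $R_0$ as a ring, and generates $R_0$ as an $R_0^p$-module. Let $g_0$ be the product of the nonzero elements of $W$ and of an element whose inversion makes $R_0$ normal. Then $R$ is normal and spanned by $Q=R^\times$. Moreover, $W$ generates $R$ over $R^p$.

Let $\lambda$ be a nonzero linear form and $q\in Q$. The set $\{h\in W:\lambda(qhR^p)=0\}$ is a proper subspace of $W$. So $\lambda$ sees $qhQ^p$ for a proportion strictly greater than $1-1/p$ of the nonzero $h\in W$. Averaging over $q\in Q/Q^p$ gives $\theta>1-1/p\ge1/p$.

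*Finite presentation.* By [BS80] and [BG84, Theorem 8.1], the group $R\rtimes Q$ is finitely presented provided that any two valuations $v,v'\colon R\to\mathbb R\cup\{\infty\}$ with $v=-v'$ on $Q$ vanish on $Q$.

Let $v,v'$ be such a pair, and suppose $h,1+h\in Q$. If $v(h)>0$, then $v(1+h)=0$ while $v'(1+h)=v'(h)<0$, which is absurd. By symmetry, $v(h)=0$. This settles case (1).

In case (2), it shows that $v$ and $v'$ vanish on $W\setminus\{0\}$. Both are then nonnegative on $R_0$, so they vanish on $R_0\cap Q$. This set generates $Q$. ∎

## References

[Aus16] T. Austin, *Integrable measure equivalence for groups of polynomial growth*, with an appendix by L. Bowen, Groups Geom. Dyn. 10 (2016).

[Bau73] G. Baumslag, *Subgroups of finitely presented metabelian groups*, J. Austral. Math. Soc. 16 (1973).

[Bel68] R. M. Belinskaya, *Partitions of Lebesgue space in trajectories defined by ergodic automorphisms*, Funct. Anal. Appl. 2 (1968).

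[BFS13] U. Bader, A. Furman, R. Sauer, *Integrable measure equivalence and rigidity of hyperbolic lattices*, Invent. Math. 194 (2013).

[BG84] R. Bieri, J. R. J. Groves, *The geometry of the set of characters induced by valuations*, J. Reine Angew. Math. 347 (1984).

[Bha03] S. Bhattacharya, *Higher order mixing and rigidity of algebraic actions on compact abelian groups*, Israel J. Math. 137 (2003).

[BS80] R. Bieri, R. Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. 41 (1980).

[Der07] H. Derksen, *A Skolem–Mahler–Lech theorem in positive characteristic and finite automata*, Invent. Math. 168 (2007).

[DKLMT22] T. Delabie, J. Koivisto, F. Le Maître, R. Tessera, *Quantitative measure equivalence between amenable groups*, Ann. H. Lebesgue 5 (2022).

[DKT25] T. Delabie, J. Koivisto, R. Tessera, *Measure equivalence and sofic approximations*, arXiv:2506.21750.

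[FF86] A. Fieldsteel, N. Friedman, *Restricted orbit changes of ergodic $\mathbb Z^d$-actions to achieve mixing and completely positive entropy*, Ergodic Theory Dynam. Systems 6 (1986).

[FM00] B. Farb, L. Mosher, *Problems on the geometry of finitely generated solvable groups*, Contemp. Math. 262 (2000).

[Fur99] A. Furman, *Gromov's measure equivalence and rigidity of higher rank lattices*, Ann. of Math. 150 (1999).

[GT24] A. Genevois, R. Tessera, *Asymptotic geometry of lamplighters over one-ended groups*, Invent. Math. 238 (2024).

[Har64] L. H. Harper, *Optimal assignments of numbers to vertices*, J. Soc. Indust. Appl. Math. 12 (1964).

[Har77] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[HH23] C. Horbez, J. Huang, *Integrable measure equivalence rigidity of right-angled Artin groups via quasi-isometry*, arXiv:2309.12147.

[Kid11] Y. Kida, *Rigidity of amalgamated free products in measure equivalence*, J. Topol. 4 (2011).

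[Led78] F. Ledrappier, *Un champ markovien peut être d'entropie nulle et mélangeant*, C. R. Acad. Sci. Paris 287 (1978).

[OW80] D. Ornstein, B. Weiss, *Ergodic theory of amenable group actions I: the Rohlin lemma*, Bull. Amer. Math. Soc. 2 (1980).

[Sha04] Y. Shalom, *Harmonic analysis, cohomology, and the large-scale geometry of amenable groups*, Acta Math. 192 (2004).
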